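\documentclass[11pt]{amsart}
\usepackage{amssymb, enumerate}

\numberwithin{equation}{section}

\newenvironment{enumeratea}{\begin{enumerate}[\upshape (a)]}{\end{enumerate}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\rB{\mathrm{B}}
\newcommand\car{\mathrm{C}}
\newcommand\Br{\operatorname{Br}}
\newcommand\dlog{\operatorname{dlog}}
\newcommand\alt{{\textstyle\bigwedge^{2}}}

\begin{document}

\title[On the Noether problem for group schemes of class two]{On the Noether problem\\for finite group schemes of class two}
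\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over every algebraically closed field of positive characteristic there is an infinitesimal group scheme whose classifying space is not retract rational; the case of characteristic $2$ was open. The obstruction is a differential form introduced by Erol and Valloni. We answer two of their questions on when this form is unramified, and we lift the obstruction to characteristic $0$, where it applies to finite $p$-groups with stable commutator map.
\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a finite group scheme over an algebraically closed field $k$, and let $U$ be a generically free representation of $G$. The Noether problem asks whether the field $k(U)^{G}$ is rational. The weaker property of being retract rational does not depend on $U$, and is regarded as a property of the classifying space $\rB G$. Counterexamples among ordinary finite groups have been known for a long time. Merkurjev asked whether there are connected ones, not necessarily smooth (\cite{merkurjev}), and Otabe singled out the case of finite connected, that is, infinitesimal, group schemes (\cite{otabe}). The earlier results closest to ours are these.

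\begin{enumerate}

\item The first counterexamples over $\CC$ are due to Saltman (\cite{saltman}). They are $p$-groups of class two, detected by the unramified Brauer group, which Bogomolov then computed for every finite group (\cite{bogomolov}).

\item Peyre (\cite{peyre}), and later Hoshi, Kang and Yamasaki (\cite{hky}), found $p$-groups of class two with trivial unramified Brauer group and non-trivial unramified cohomology in degree~$3$.

\item Otabe proved that $\rB G$ is retract rational for several families of infinitesimal group schemes (\cite{otabe}).

\item Very recently Erol and Valloni gave the first infinitesimal counterexamples, in characteristic $p \geq 5$ (\cite{erol-valloni}). They point out that their argument also works for $p = 3$. It gives nothing for $p = 2$.

\end{enumerate}

The method of \cite{erol-valloni} is the following. In a field $K$ of characteristic $p$, a $1$-form $\eta$ defines a Brauer class $\beta(\eta)$. Suppose that $a_{1}$, \dots,~$a_{n} \in K$ satisfy $\beta(a_{i}\,da_{j}) = 0$ for all $i < j$, where $n \geq 3$ and $p \geq 5$. Then the form $da_{1} \wedge \dots \wedge da_{n}$ has no pole on any model of $K$. The generic torsor under a suitable central extension of $\alpha_{p}^{n}$ by a power of $\mu_{p}$ provides such elements, with non-zero form; and a retract rational field has no such form.

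In \cite[Remark~4.7]{erol-valloni} the authors ask which sets of pairs $\{i,j\}$ are enough to force $da_{1} \wedge \dots \wedge da_{n}$ to be unramified, and what the smallest possible number of pairs is. They also propose to study arbitrary central extensions of $\alpha_{p}^{n}$ by $\mu_{p}^{m}$. We prove the following; precise statements are in Section~\ref{sec:main}.

\begin{enumerate}

\item There are infinitesimal counterexamples in every positive characteristic. For $p = 2$ we give two kinds, the smallest of our examples being an extension of $\alpha_{2}^{3}$ by $\mu_{2}^{9}$.

\item For $p \geq 5$, a set of pairs is enough exactly when the graph that it defines has no bipartite component, and has a fractional perfect matching with all weights strictly between $0$ and $1 - 1/p$.

\item For $p \geq 5$ the smallest number of pairs is $n$, except that it is $6$ for $n = 4$.

\item For an arbitrary system of alternating relations, and $p \geq n+2$, the form is forced to be unramified exactly when the system is stable in the sense of geometric invariant theory.

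\item The obstruction lifts to characteristic $0$. If $P$ is a group of exponent $p$ and class two with $n \leq p-2$ generators and stable commutator map, then $\rB P$ is not retract rational over $\CC$. For $p \geq 5$ the same is true for the group attached to any non-bipartite graph, although its unramified Brauer group is $0$.

\end{enumerate}

We do not classify the extensions of $\alpha_{p}^{n}$ by $\mu_{p}^{m}$ with retract rational classifying space; what is left open is explained in Section~\ref{sec:final}.

We owe to \cite{erol-valloni} the form, the construction of the group schemes, and the case $q = p$ of Proposition~\ref{prop:pole}. The use of differential forms in characteristic $p$ to obstruct rationality in characteristic $0$ goes back to Koll\'ar (\cite{kollar}) and Totaro (\cite{totaro}), and appears in connection with the Noether problem in work of Ambrosi and Valloni (\cite{ambrosi-valloni}). There are four new ingredients here. Killing all the $\FF_{q}$-multiples of a symbol divides pole orders by $q$ rather than by $p$. The resulting estimates can be combined by averaging over forests, or by the Hilbert--Mumford criterion. In characteristic $2$ there is an additional identity, involving three symbols at a time. Finally, the passage to characteristic $0$ is made by varying a Gauss norm on a line, so that no proper model, and no resolution of singularities, is needed.

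\section{Notations and conventions}

We fix an algebraically closed field $k$ of characteristic $p > 0$. The letter $q$ denotes a power $p^{f}$ of $p$, with $f \geq 1$, and $\FF_{q}$ is considered as a subfield of $k$. For a real number $s$ we set $s^{+} = \max(s,0)$.

A \emph{function field} is a finitely generated extension $K$ of $k$; its differential forms are taken relative to $k$. A valuation of $K$ is \emph{divisorial} if its ring $R$ is the local ring of a prime divisor on a normal model of $K$. A form in $\Omega^{j}_{K}$ is \emph{regular} at this valuation if it lies in $\Omega^{j}_{R}$, and it is \emph{unramified} if it is regular at every divisorial valuation.

A variety is \emph{retract rational} if the identity of some non-empty open subset factors through an open subset of an affine space. This implies that it is separably unirational. A function field with a non-zero unramified form of positive degree is not separably unirational (\cite[Lemma~2.4]{erol-valloni}).

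For $c \in K$ and $b \in K^{*}$, let $[c,b) \in \Br K$ be the class of the algebra with generators $x$, $y$ and relations $x^{p} - x = c$, $y^{p} = b$, $yxy^{-1} = x+1$. There is an additive map
   \[
   \beta\colon \Omega^{1}_{K} \longrightarrow \Br K, \qquad \beta(c \dlog b) = [c,b).
   \]
Its kernel is described by a theorem of Kato (see \cite[Theorem~9.2.4]{gille-szamuely}). Denoting the Cartier operator by $\car$, we have $\beta(\eta) = 0$ if and only if there is a $1$-form $\theta$ such that
   \begin{equation}\label{eq:kato}
   d(\eta + \theta) = 0 \quad\text{and}\quad \car(\eta + \theta) = \theta.
   \end{equation}
In particular $\beta$ vanishes on exact forms. It also vanishes on the forms $b\,db$: these are exact for odd $p$, while for $p = 2$ we have $[b^{2},b) = [b,b) = \beta(db)$.

We set $V = k^{n}$, with $n \geq 2$, and call $e_{1}$, \dots,~$e_{n}$ its standard basis. If $a\colon V \to K$ is a $k$-linear map we write $a_{i} = a(e_{i})$ and
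   \[
   \omega_{a} = da_{1} \wedge \dots \wedge da_{n}.
   \]
The kernel of $V \otimes_{k} V \to \alt V$ is additively generated by the elements $x \otimes x$. Hence there is an additive map
   \[
   \beta_{a}\colon \alt V \longrightarrow \Br K, \qquad
   \beta_{a}(x \wedge y) = \beta\bigl(a(x)\, da(y)\bigr).
   \]

Graphs have vertex set $\{1, \dots, n\}$, and have no loops or multiple edges. An isolated vertex counts as a bipartite component. Given $m \in \RR^{n}$ and an edge $e = \{i,j\}$, we set $s_{e} = s_{e}(m) = m_{i} + m_{j}$.

\section{The main results}\label{sec:main}

Let $W$ be a finite additive subgroup of $\alt V$. A linear map $a$ from $V$ to a function field \emph{kills} $W$ if $\beta_{a}(W) = 0$. We call $W$ \emph{unramified} if $\omega_{a}$ is unramified for every $a$ that kills $W$.

The \emph{support} of $W$ in a basis $f_{1}$, \dots,~$f_{n}$ of $V$ is the graph whose edges are the pairs $\{i,j\}$ such that $f_{i} \wedge f_{j}$ has non-zero coefficient in some element of $W$. We call $W$ \emph{stable} if in no basis is there a non-zero $m \in \ZZ^{n}$ with $\sum_{i} m_{i} = 0$ and $s_{e}(m) \leq 0$ for all edges $e$ of the support. By the Hilbert--Mumford criterion (\cite[Theorem~2.1]{git}), this says that the tuple of elements of $W$ is a properly stable point for the action of $\mathrm{SL}(V)$. In particular, stability is preserved when $k$ is extended.

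\begin{theorem}\label{thm:stable}
Let $W$ be a finite $\FF_{q}$-subspace of $\alt V$.
\begin{enumeratea}
\item If $W$ is unramified, then it is stable.
\item If $W$ is stable and $q \geq n+2$, then it is unramified.
\end{enumeratea}
\end{theorem}

The proof is in Section~\ref{sec:stable}.

For a graph $\Gamma$, denote by $W_{\Gamma,q}$ the $\FF_{q}$-span of the elements $e_{i} \wedge e_{j}$, where $\{i,j\}$ is an edge. The questions of Erol and Valloni concern the groups $W_{\Gamma,p}$. For these there is an exact criterion, with no bound on $n$.

\begin{theorem}\label{thm:graph}
Assume that $q \geq 5$. Then $W_{\Gamma,q}$ is unramified if and only if both of the following conditions hold.
\begin{enumeratea}
\item No connected component of\/ $\Gamma$ is bipartite.
\item One can attach to the edges real numbers $y_{e}$, with $0 < y_{e} < 1 - 1/q$, in such a way that $\sum_{e \ni i} y_{e} = 1$ for every vertex $i$.
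\end{enumeratea}
\end{theorem}

\begin{corollary}\label{cor:minimum}
Assume that $q \geq 5$ and $n \geq 3$. If $n \neq 4$, the least number of edges of a graph $\Gamma$ for which $W_{\Gamma,q}$ is unramified is $n$, and it is attained exactly by the disjoint unions of odd cycles. If $n = 4$, only the complete graph has this property.
\end{corollary}

Both are proved in Section~\ref{sec:graphs}. The estimates behind these results are too weak when $q = 2$. Nevertheless, the criterion of Erol and Valloni survives in this case too, as we show in Section~\ref{sec:two}.

\begin{theorem}\label{thm:two}
If $p = 2$ and $\Gamma$ is the complete graph on $n \geq 5$ vertices, then $W_{\Gamma,2}$ is unramified.
\end{theorem}

To a subgroup $W \subseteq \alt V$ of order $p^{m}$ we attach, in Section~\ref{sec:proofs}, a central extension
   \[
   1 \longrightarrow \mu_{p}^{m} \longrightarrow G_{W} \longrightarrow \alpha_{p}^{n} \longrightarrow 1.
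   \]

\begin{theorem}\label{thm:infinitesimal}
Suppose that $W$ is unramified, or that $W = W_{\Gamma,q}$, where $q \geq 5$ and $\Gamma$ is not bipartite. Then $\rB G_{W}$ is not separably unirational, and so it is not retract rational.
\end{theorem}

\begin{corollary}
Over every algebraically closed field of positive characteristic there is an infinitesimal group scheme $G$ such that $\rB G$ is not retract rational.
\end{corollary}

It suffices to take for $\Gamma$ a triangle, and any $q \geq 5$. For $p = 2$ and $q = 8$ we get an extension of $\alpha_{2}^{3}$ by $\mu_{2}^{9}$. Theorem~\ref{thm:two} gives a second example, an extension of $\alpha_{2}^{5}$ by $\mu_{2}^{10}$.

Now let $p$ be odd, and let $P$ be a finite group of exponent $p$ and nilpotency class two. Identify $\operatorname{Hom}(P, \FF_{p})$ with $\FF_{p}^{n}$. The dual of the commutator map embeds $\operatorname{Hom}([P,P], \FF_{p})$ into $\alt \FF_{p}^{n}$; call $W_{P}$ its image. Every non-zero subgroup of $\alt \FF_{p}^{n}$ arises in this way. We regard $W_{P}$ as a subgroup of $\alt V$, with $k = \overline{\FF}_{p}$.

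\begin{theorem}\label{thm:complex}
The classifying space $\rB P$ is not retract rational over $\CC$ in each of the following cases.
\begin{enumeratea}
\item $W_{P}$ is stable and $p \geq n+2$.
\item $W_{P} = W_{\Gamma,p}$, where $p \geq 5$ and $\Gamma$ is not bipartite.
\item $W_{P} = W_{\Gamma,3}$, where $\Gamma$ contains a cycle of odd length at least $5$.
\end{enumeratea}
\end{theorem}

In the last two cases the annihilator of $W_{P}$ is spanned by decomposable bivectors, so the unramified Brauer group is $0$, by Bogomolov's formula (\cite{bogomolov}).

\section{Preliminaries on logarithmic forms}

Let $v$ be a divisorial valuation of a function field $K$, with ring $R$ and residue field $\kappa$. Choose a uniformizer $x_{1}$, and units $x_{2}$, \dots,~$x_{d}$ that lift a $p$-basis of $\kappa$. Then $x_{1}$, \dots,~$x_{d}$ is a $p$-basis of $K$, and the forms $\dlog x_{l}$ are a basis of the lattice $\Lambda \subseteq \Omega^{1}_{K}$ of forms with at most a logarithmic pole. If $\xi \in \Omega^{j}_{K}$, we denote by $v(\xi)$ the least valuation of its coefficients with respect to a basis of $\bigwedge^{j}\Lambda$. Clearly $v(\xi \wedge \xi') \geq v(\xi) + v(\xi')$.

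The next lemma is standard; compare \cite[Section~2.3]{erol-valloni}.

\begin{lemma}\label{lem:log}\hfil
\begin{enumeratea}
\item For every form $\xi$ we have $v(d\xi) \geq v(\xi)$.
\item Every $b \in K$ is congruent modulo $K^{p}$ to an element $b'$ with $v(b') = v(db)$.
\item For every closed $1$-form $\xi$ we have $v(\car\xi) \geq v(\xi)/p$.
\item A form $\xi$ with $v(\xi) > 0$ is regular, and so is a form $db$ with $v(db) \geq 0$.
\end{enumeratea}
\end{lemma}

\begin{proof}
An element $b \in K$ has a unique expansion $b = \sum_{\nu} b_{\nu}^{p}x^{\nu}$, where $\nu$ runs over $\{0, \dots, p-1\}^{d}$. Its valuation is the least valuation of a term. Indeed, non-zero terms with the same valuation have the same $\nu_{1}$, and the monomials in the residues of $x_{2}$, \dots,~$x_{d}$ are linearly independent over $\kappa^{p}$. The formula
   \[
   db = \sum_{l} \Bigl(\sum_{\nu} \nu_{l}\, b_{\nu}^{p}x^{\nu}\Bigr)\dlog x_{l}
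   \]
now gives (a), and it gives (b) with $b' = b - b_{0}^{p}$. The Cartier operator acts on a closed $1$-form by replacing each of its coefficients $b$ with $b_{0}$; this gives (c). The first half of (d) holds because $x_{1}\dlog x_{1} = dx_{1}$, and the second follows from (b).
\end{proof}

\begin{proposition}\label{prop:pole}
Let $\eta$ be a $1$-form such that $\beta(c\eta) = 0$ for all $c \in \FF_{q}$. If $s \geq 0$ and $v(\eta) \geq -s$, then $v(d\eta) \geq -s/q$.
\end{proposition}

\begin{proof}
The conditions \eqref{eq:kato} are $\FF_{p}$-linear in the pair $(\eta,\theta)$. So, working with a basis of $\FF_{q}$, we find an $\FF_{p}$-linear map $c \mapsto \theta_{c}$ such that $c\eta + \theta_{c}$ is closed and $\car(c\eta + \theta_{c}) = \theta_{c}$.

An $\FF_{p}$-linear map from $\FF_{q}$ to an $\FF_{q}$-vector space is a combination of the maps $c \mapsto c^{p^{j}}$, for $j \in \ZZ/f\ZZ$, with uniquely determined vector coefficients. Write
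   \[
   \theta_{c} = \sum_{j} c^{p^{j}}\vartheta_{j}
   \quad\text{and}\quad
   c\eta + \theta_{c} = \sum_{j} c^{p^{j}}\vartheta'_{j},
   \]
so that $\vartheta'_{0} = \vartheta_{0} + \eta$, and $\vartheta'_{j} = \vartheta_{j}$ for $j \neq 0$. By uniqueness, every $\vartheta'_{j}$ is closed and $\car\vartheta'_{j} = \vartheta_{j-1}$. Going once around $\ZZ/f\ZZ$ we obtain
   \[
   \vartheta_{0} = \car^{f}(\vartheta_{0} + \eta).
   \]
By Lemma~\ref{lem:log}~(c), this implies $q\,v(\vartheta_{0}) \geq \min\bigl(v(\vartheta_{0}), -s\bigr)$. Since $s \geq 0$, the inequality $v(\vartheta_{0}) < -s$ is impossible; hence $v(\vartheta_{0}) \geq -s/q$. We conclude by noticing that $d\eta = -d\vartheta_{0}$.
\end{proof}

\begin{corollary}\label{cor:pole}
Let $W$ be a finite $\FF_{q}$-subspace of $\alt V$, let $a\colon V \to K$ kill $W$, and let $\sum_{i<j} c_{ij}\,e_{i}\wedge e_{j}$ be an element of $W$. Suppose that $s \geq 0$, and that $v(da_{i}) + v(da_{j}) \geq -s$ whenever $c_{ij} \neq 0$. Then
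   \[
   v\Bigl(\sum_{i<j} c_{ij}\, da_{i}\wedge da_{j}\Bigr) \geq -s/q.
   \]
\end{corollary}

\begin{proof}
Adding $p$-th powers to the $a_{i}$ changes $a_{i}\,da_{j}$ by an exact form, so it changes neither $\beta_{a}$ nor the $da_{i}$. Thus by Lemma~\ref{lem:log}~(b) we may assume that $v(a_{i}) = v(da_{i})$. Now apply the Proposition to $\eta = \sum_{i<j} c_{ij}a_{i}\,da_{j}$.
\end{proof}

For the passage to characteristic $0$ we will need slightly more than unramifiedness. Let us call $W$ \emph{tight} if, for every $a\colon V \to K$ that kills $W$ and every divisorial valuation $v$ of $K$,
   \[
   \text{either}\quad v(\omega_{a}) > 0, \quad\text{or}\quad v(da_{i}) \geq 0 \text{ for all } i.
   \]
By Lemma~\ref{lem:log}~(d), a tight subgroup is unramified. In checking tightness we may always assume that $\omega_{a} \neq 0$.

In the opposite direction, poles will be produced as follows.

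\begin{lemma}\label{lem:toric}
Let $K = k(z_{1}, \dots, z_{n})$, and let $v$ be the monomial valuation with given integer values $v(z_{i})$, not all $0$. Let $a\colon V \to K$ be a linear map with the following properties.
\begin{enumeratea}
\item $\omega_{a} = u \dlog z_{1} \wedge \dots \wedge \dlog z_{n}$, where $v(u) \leq 0$.
\item Every element of $\beta_{a}(W)$ is a sum of classes $[c,b)$ with $v(c) \geq 0$.
\end{enumeratea}
Then $W$ is not unramified.
\end{lemma}

\begin{proof}
After a monomial change of variables, $v$ is a positive multiple of the $z_{1}$-adic valuation. So it is divisorial, up to normalization, and $\omega_{a}$ has a pole there. Let $K'$ be obtained from $K$ by adjoining a root of $X^{p} - X = c$ for each of the finitely many elements $c$ that appear in (b). The composite $V \to K'$ kills $W$. Since $K'/K$ is \'etale over $v$, the form $\omega_{a}$ still has a pole at each extension of $v$ to $K'$.
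\end{proof}

\section{On stable subgroups}\label{sec:stable}

For $m \in \RR^{n}$ and $t > 0$, let $m^{t} \in \{0, \pm 1\}^{n}$ be the vector whose $i$-th entry is the sign of $m_{i}$ if $|m_{i}| > t$, and is $0$ otherwise. Then $m = \int_{0}^{\infty} m^{t}\,dt$. The entries of $m^{t}$ are obtained from those of $m$ by applying an odd non-decreasing function. Hence $s_{e}(m) \leq 0$ implies $s_{e}(m^{t}) \leq 0$, and $s_{e}(m) \geq 0$ implies $s_{e}(m^{t}) \geq 0$. In particular
   \begin{equation}\label{eq:layers}
   s_{e}(m)^{+} = \int_{0}^{\infty} s_{e}(m^{t})^{+}\,dt.
   \end{equation}

\begin{lemma}\label{lem:margin}
Let $W$ be stable, and let $\Gamma$ be its support in a basis of $V \otimes_{k} \kappa$, where $\kappa$ is an extension of $k$. If $m \in \RR^{n}$ satisfies $s_{e}(m) \leq 0$ for all edges $e$ of\/ $\Gamma$, then
   \[
   \sum_{i} m_{i} \leq -\max_{i}|m_{i}|.
   \]
\end{lemma}

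\begin{proof}
The vector $m^{t}$ is non-zero for $t < \max_{i}|m_{i}|$. So, by integrating, we reduce to showing that a non-zero $m \in \{0, \pm 1\}^{n}$ as in the statement has negative sum.

Suppose that $\sigma = \sum_{i} m_{i} \geq 0$. The vector $m' = nm - \sigma\cdot(1, \dots, 1)$ has sum $0$, and $s_{e}(m') \leq 0$ for all edges. By stability $m' = 0$, which forces $m = (1, \dots, 1)$. Then $\Gamma$ has no edges, so $W = 0$; but $0$ is not stable.
\end{proof}

\begin{proposition}\label{prop:stable-tight}
A stable finite $\FF_{q}$-subspace $W \subseteq \alt V$ is tight if $q \geq n+2$.
\end{proposition}

\begin{proof}
Let $a\colon V \to K$ kill $W$, with $\omega_{a} \neq 0$, and let $v$ be a divisorial valuation. The $K$-linear map $D\colon V \otimes_{k} K \to \Omega^{1}_{K}$ that sends $e_{i}$ to $da_{i}$ is injective. By the theory of elementary divisors, there are a basis $f_{1}$, \dots,~$f_{n}$ of $V \otimes_{k} R$, elements $\xi_{1}$, \dots,~$\xi_{n}$ that are part of a basis of $\Lambda$, and integers $h_{1} \geq \dots \geq h_{n}$, such that
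   \[
   Df_{i} = x_{1}^{-h_{i}}\xi_{i}.
   \]
We have $h_{1} = -\min_{i} v(da_{i})$ and $v(\omega_{a}) = -\sum_{i} h_{i}$. So we must show that if $h_{1} > 0$, then $\sum_{i} h_{i} < 0$.

Write an element of $W$ as $\sum_{i<j} r_{ij}\,f_{i} \wedge f_{j}$, with $r_{ij} \in R$. Its image in $\Omega^{2}_{K}$ has valuation $\min_{i<j}\bigl(v(r_{ij}) - h_{i} - h_{j}\bigr)$, and by Corollary~\ref{cor:pole} this is at least $-2h_{1}/q$. Therefore
   \[
   h_{i} + h_{j} \leq 2h_{1}/q
   \]
for every edge $\{i,j\}$ of the support of $W$ in the basis of $V \otimes_{k}\kappa$ given by the residues of the $f_{i}$. Lemma~\ref{lem:margin}, applied to $m_{i} = h_{i} - h_{1}/q$, gives $\sum_{i} h_{i} - nh_{1}/q \leq -(h_{1} - h_{1}/q)$. That is,
   \[
   \sum_{i} h_{i} \leq \Bigl(\frac{n+1}{q} - 1\Bigr)h_{1} < 0. \qedhere
   \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Part (b) follows from the Proposition. For part (a), suppose that $W$ is not stable. A change of basis only multiplies $\omega_{a}$ by a constant, so we may assume that there is a vector $m$ violating stability in the standard basis. Take $K = k(z_{1}, \dots, z_{n})$, with $a_{i} = z_{i}$ and $v(z_{i}) = -m_{i}$. Then Lemma~\ref{lem:toric} applies. Indeed, $u = z_{1}\cdots z_{n}$ has valuation $0$; and $\beta_{a}(c\,e_{i}\wedge e_{j}) = [cz_{i}z_{j}, z_{j})$, where $v(cz_{i}z_{j}) \geq 0$ if $\{i,j\}$ is in the support of $W$.
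\end{proof}

\section{On graphs}\label{sec:graphs}

In this section we set $\gamma = 1 - 1/q$. By a \emph{forest} of $\Gamma$ we mean a set of edges containing no cycle. We will use a theorem of Edmonds (\cite{edmonds}): a family of non-negative real numbers $z_{e}$, indexed by the edges, is a convex combination of characteristic functions of forests if and only if $\sum_{e \subseteq S} z_{e} \leq |S| - 1$ for every set $S$ of at least two vertices.

\begin{lemma}\label{lem:forest}
Let $a\colon V \to K$ kill $W_{\Gamma,q}$, with $\omega_{a} \neq 0$. Let $v$ be a divisorial valuation, and set $m_{i} = -v(da_{i})$. Then for every forest $F$ of\/ $\Gamma$ we have
   \[
   v(\omega_{a}) \geq -\sum_{i} m_{i} + \gamma\sum_{e \in F} s_{e}^{+}.
   \]
\end{lemma}

\begin{proof}
For every edge $e = \{i,j\}$ we have
   \[
   v(da_{i} \wedge da_{j}) \geq -s_{e} + \gamma s_{e}^{+};
   \]
this is obvious if $s_{e} \leq 0$, and is Corollary~\ref{cor:pole} if $s_{e} > 0$. The form $x_{1}^{m_{i}}da_{i}$ is part of a basis of $\Lambda$. Removing from $da_{j}$ its component along this basis vector, we find $g \in K$ with
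   \[
   v(da_{j} - g\,da_{i}) = v(da_{i} \wedge da_{j}) + m_{i} \geq -m_{j} + \gamma s_{e}^{+}.
   \]
Choose a root in each tree of $F$. For every vertex $j$ that has a parent $i$, replace the factor $da_{j}$ of $\omega_{a}$ with $da_{j} - g\,da_{i}$. This substitution is unitriangular, so it leaves $\omega_{a}$ unchanged; and the valuations of the new factors add up to at least the required amount.
\end{proof}

\begin{proposition}\label{prop:graph-tight}
Suppose that $\Gamma$ has no bipartite component, and that there are real numbers $y_{e} > 0$ such that $\sum_{e \ni i} y_{e} = 1$ for every vertex $i$, and
   \begin{equation}\label{eq:subsets}
   \sum_{e \subseteq S} y_{e} < \gamma\,(|S| - 1)
   \end{equation}
for every set $S$ of at least two vertices. Then $W_{\Gamma,q}$ is tight.
\end{proposition}

\begin{proof}
By Edmonds' theorem, for small $\epsilon > 0$ the family $(1+\epsilon)y_{e}/\gamma$ is a convex combination of forests. Let us take the corresponding average of the inequalities of Lemma~\ref{lem:forest}. Since $\sum_{i} m_{i} = \sum_{e} y_{e}s_{e}$, we get
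   \[
   v(\omega_{a}) \geq \sum_{e} y_{e}\bigl((1+\epsilon)s_{e}^{+} - s_{e}\bigr).
   \]
The term corresponding to $e$ is $0$ if $s_{e} = 0$, and is positive otherwise. So either $v(\omega_{a}) > 0$, or $s_{e} = 0$ for all edges. In the second case all the $m_{i}$ are $0$, because every component of $\Gamma$ contains an odd cycle.
\end{proof}

\begin{corollary}\label{cor:cycle}
Let $\Gamma$ be a cycle of odd length $n$. Then $W_{\Gamma,q}$ is tight if $q \geq 5$, and also if $q \geq 3$ and $n \geq 5$.
\end{corollary}

\begin{proof}
Take $y_{e} = 1/2$. For a proper subset $S$ the inequality \eqref{eq:subsets} holds because $\gamma > 1/2$. For the set of all vertices it reads $n/2 < \gamma(n-1)$, which is true in both cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Assume (a) and (b). Then \eqref{eq:subsets} holds when $|S| = 2$, by hypothesis. When $|S| \geq 3$ it is automatic, because $\gamma \geq 4/5$ and
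   \[
   \sum_{e \subseteq S} y_{e} \leq \frac{|S|}{2} \leq \frac{3}{4}(|S| - 1).
   \]
So $W_{\Gamma,q}$ is tight, by Proposition~\ref{prop:graph-tight}.

Now suppose that (a) or (b) fails. For $m \in \RR^{n}$ set
   \[
   \Psi(m) = \sum_{i} m_{i} - \gamma\sum_{e} s_{e}(m)^{+}.
   \]

First we find a non-zero $m$ with $\Psi(m) \geq 0$. If there is a bipartite component, give the value $1$ to its larger side, $-1$ to the other side, and $0$ to the remaining vertices. If (b) fails, the vector $(1, \dots, 1)$ is not in the convex set formed by the vectors $\bigl(\sum_{e \ni i} y_{e}\bigr)_{i}$ with $0 < y_{e} < \gamma$. Hence there is a non-zero $m$ such that $\sum_{i} m_{i} \geq \sum_{e} y_{e}s_{e}(m)$ for all these $y$; and the supremum of the right hand side is $\gamma\sum_{e}s_{e}(m)^{+}$.

Next we simplify $m$. By \eqref{eq:layers} we have $\Psi(m) = \int_{0}^{\infty}\Psi(m^{t})\,dt$, so there are non-zero vectors in $\{0, \pm 1\}^{n}$ on which $\Psi \geq 0$. Let $m$ be one of these with least sum. Then the edges with $s_{e} > 0$ are pairwise disjoint. In fact, if two of them contained a vertex $i$, we would have $m_{i} \geq 0$, and lowering $m_{i}$ by $1$ would raise $\Psi$ by at least $2\gamma - 1 > 0$. The new vector would have $\Psi > 0$, hence would be non-zero, against the choice of $m$. Call $M$ the set of these edges.

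Finally we apply Lemma~\ref{lem:toric}. For each $e = \{i,j\} \in M$, with $i < j$, set
   \[
   a_{i} = \frac{z_{i}^{q} - z_{i}}{z_{j}}, \qquad a_{j} = z_{j}, \qquad
   v(z_{i}) = -s_{e}, \qquad v(z_{j}) = -qm_{j}.
   \]
For each vertex $l$ that lies on no edge of $M$, set $a_{l} = z_{l}$ and $v(z_{l}) = -qm_{l}$. The values of $v$ on the variables are not all $0$, and $v(a_{i}) = -qm_{i}$ for every vertex $i$.

Let $c \in \FF_{q}$, and let $\{i,j\}$ be an edge, with $i < j$; then $\beta_{a}(c\,e_{i}\wedge e_{j}) = [ca_{i}a_{j}, a_{j})$. If the edge is in $M$ this class is $0$, because $ca_{i}a_{j} = (cz_{i})^{q} - cz_{i}$ is of the form $g^{p} - g$. If it is not, then $v(ca_{i}a_{j}) \geq 0$. Furthermore, for an edge in $M$ we have
   \[
   da_{i} \wedge da_{j} = -z_{i}\dlog z_{i} \wedge \dlog z_{j}.
   \]
So $\omega_{a} = u\dlog z_{1} \wedge \dots \wedge \dlog z_{n}$, where
   \[
   v(u) = -q\sum_{i} m_{i} + (q-1)\sum_{e \in M} s_{e} = -q\Psi(m) \leq 0.
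   \]
Hence $W_{\Gamma,q}$ is not unramified.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimum}]
Condition (b) forces every vertex to have degree at least $2$. So there are at least $n$ edges, and equality holds only for disjoint unions of cycles, which must be odd by (a). Conversely, such a union satisfies both conditions, with $y_{e} = 1/2$; and there is one for every $n \geq 3$ other than $4$.

Let $n = 4$. The complete graph satisfies the conditions, with $y_{e} = 1/3$. Suppose that (b) holds and that $\{1,2\}$ is not an edge. Then the edges between $\{1,2\}$ and $\{3,4\}$ have total weight $2$, which leaves no weight for $\{3,4\}$. So this is not an edge either, and $\Gamma$ is bipartite.
\end{proof}

\section{On complete graphs in characteristic $2$}\label{sec:two}

In this section $p = 2$.

\begin{lemma}\label{lem:quaternion}
If $\beta(b'\,db) = 0$ and $db \neq 0$, there exists $u \in K$ such that $db' = u^{2}db + du$.
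\end{lemma}

\begin{proof}
Set $c = bb'$, so that $[c,b) = 0$. We claim that $c = x^{2} + x + by^{2}$ for some $x$ and $y$ in $K$. This is clear if $X^{2} + X + c$ has a root. Otherwise $b$ is a norm from the corresponding quadratic extension, that is, $b = g^{2} + gh + ch^{2}$. Since $b$ is not a square we have $h \neq 0$, and we can take $x = g/h$ and $y = 1/h$. Setting $u = x/b$ we get $b' = bu^{2} + u + y^{2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We show that $W = W_{\Gamma,2}$ is tight. Let $a$ kill $W$, with $\omega_{a} \neq 0$. After renumbering, we may assume that
   \[
   m = -v(da_{1}) = -\min_{i} v(da_{i}) > 0;
   \]
we have to prove that $v(\omega_{a}) > 0$.

By the Lemma, for $j \geq 2$ we can write $da_{j} = u_{j}^{2}\,da_{1} + du_{j}$. We have $v(u_{j}) \geq 0$, since otherwise $v(da_{j}) = 2v(u_{j}) - m < -m$. The group $W$ is invariant under $\mathrm{GL}_{n}(\FF_{2})$, so we are free to replace $a_{j}$ with $a_{j} + a_{1}$; this replaces $u_{j}$ with $u_{j} + 1$. Thus we may assume that all the $u_{j} + 1$ are units. Renumbering again, we may also assume that $e = v(u_{2})$ is the least of the $v(u_{j})$. We have
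   \[
   \omega_{a} = da_{1} \wedge du_{2} \wedge \dots \wedge du_{n}.
   \]
If $2e \geq m$, then $v(\omega_{a}) \geq -m + (n-1)m/2 > 0$. So suppose that $2e < m$.

Fix $j \geq 3$. By the Lemma again, $da_{j} = w^{2}da_{2} + dw$ for some $w \in K$. Set $r_{j} = u_{j} + u_{2}w$. Comparing the two expressions for $da_{j}$, and differentiating $r_{j}$, we find
   \begin{align*}
   r_{j}^{2}\,da_{1} &= du_{j} + w^{2}du_{2} + dw,\\
   dr_{j} &= du_{j} + w\,du_{2} + u_{2}\,dw.
   \end{align*}
Multiply the first equality by $u_{2}$, add the second, and substitute $u_{j} + r_{j}$ for $u_{2}w$. The result is
   \begin{equation}\label{eq:triangle}
   r_{j}^{2}\,(u_{2}\,da_{1} + \dlog u_{2})
   = (u_{2}+1)\,du_{j} + (u_{j}^{2} + u_{j} + r_{j})\dlog u_{2} + dr_{j}.
   \end{equation}
Suppose that $r_{j} \neq 0$. The left hand side has valuation $2v(r_{j}) + e - m$, since $e - m < 0$. The right hand side has valuation at least $\min\bigl(e, v(r_{j})\bigr)$. So either $v(r_{j}) \geq m/2$, or $v(r_{j}) \geq m - e > m/2$. Hence $v(dr_{j}) \geq m/2$, and this also holds when $r_{j} = 0$.

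Equation \eqref{eq:triangle} also shows that $du_{j} \equiv dr_{j}/(u_{2}+1)$ modulo $K\,da_{1} + K\,du_{2}$. Therefore
   \[
   \omega_{a} = (u_{2}+1)^{2-n}\, da_{1} \wedge du_{2} \wedge dr_{3} \wedge \dots \wedge dr_{n},
   \]
and $v(\omega_{a}) \geq -m + (n-2)m/2$. This is positive for $n \geq 5$.
\end{proof}

\section{Lifting}\label{sec:lifting}

In this section $p$ is odd. We denote by $C$ an algebraic closure of $\QQ_{p}$, by $\cO_{C}$ its valuation ring, and by $k = \overline{\FF}_{p}$ its residue field. Fix a primitive $p$-th root of unity $\zeta \in C$, set $\lambda = \zeta - 1$, and choose $\pi \in C$ with $\pi^{2} = \lambda^{p}$. Then $|\pi| = |p|^{p/(2p-2)}$, so that
   \[
   |p| < |\pi| < 1.
   \]
If $b$ and $b'$ are non-zero elements of an extension of $C$, we denote by $(b,b')$ the Brauer class of the symbol algebra of degree $p$ defined by $\zeta$.

By a \emph{smooth field} with coordinates $y_{1}$, \dots,~$y_{d}$ we mean the fraction field $L$ of the local ring $\cO_{L}$, at a generic point of the special fiber, of a scheme \'etale over $\cO_{C}[y_{1}^{\pm 1}, \dots, y_{d}^{\pm 1}]$. Descending to finite extensions of $\QQ_{p}$, one sees that $\cO_{L}$ is a filtered union of discrete valuation rings. So it is a valuation ring, with $|L^{*}| = |C^{*}|$, and the map $\Br \cO_{L} \to \Br L$ is injective. The residue field $\overline{L}$ is a finite separable extension of $k(y_{1}, \dots, y_{d})$.

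We define the norm of a form in $\Omega^{j}_{L/C}$ as the largest absolute value of its coefficients with respect to the products of the $\dlog y_{l}$. Then $|db| \leq |b|$ for all $b \in L$. A form $\xi$ with $|\xi| \leq 1$ has a reduction $\overline{\xi} \in \Omega^{j}_{\overline{L}}$, and reduction commutes with $d$ and with products.

\begin{lemma}\label{lem:kummer}
Let $L$ be a smooth field, and let $b \in L^{*}$ satisfy $|{\dlog b}| \leq |\pi|$. Then $b = h^{p}(1 + \pi g)$, with $h \in L^{*}$ and $g \in \cO_{L}$; and the reduction of $\pi^{-1}\dlog b$ is $d\overline{g}$.
\end{lemma}

\begin{proof}
Constants are $p$-th powers, so we may assume that $|b| = 1$. The ring $A = \cO_{C}/\pi\cO_{C}$ is a $k$-algebra. Its Frobenius map is surjective, and the elements of its maximal ideal are nilpotent. Since \'etale algebras lift uniquely through a nil ideal, there is an isomorphism
   \[
   \cO_{L}/\pi\cO_{L} \simeq \overline{L} \otimes_{k} A
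   \]
of $A[y_{1}, \dots, y_{d}]$-algebras. It commutes with the derivations $y_{l}\,\partial/\partial y_{l}$. By hypothesis these derivations kill the image of $b$. So this image lies in $\overline{L}{}^{p} \otimes_{k} A$, all of whose elements are $p$-th powers. This gives $h$ and $g$. The last statement follows from the formula $\dlog b = p\dlog h + \pi\,dg/(1 + \pi g)$, because $|p| < |\pi|$.
\end{proof}

The following computation is a borderline case of the well known analysis of symbols in $p$-adic fields (see \cite[\S 4]{bloch-kato}).

\begin{lemma}\label{lem:symbol}
Let $L$ be a smooth field, and let $g$ and $h$ be units in $\cO_{L}$. The class $(1 + \pi g, 1 + \pi h)$ lies in $\Br\cO_{L}$, and is split by a finite \'etale extension of $\cO_{L}$. Its reduction is $\pm\beta(\overline{g}\,d\overline{h})$, with a sign that does not depend on $g$ and $h$.
\end{lemma}

\begin{proof}
Set $x = \pi g$ and $y = \pi h$. The Steinberg relation gives $(1+x, -x) = 0$ and $\bigl(1 + x + xy, -x(1+y)\bigr) = 0$. From these we get
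   \[
   (1+x, 1+y) = -\Bigl(1 + \frac{xy}{1+x},\, -x(1+y)\Bigr)
   = -\bigl(1 + \lambda^{p}u,\, g(1+y)\bigr),
   \]
where $u = gh/(1+x)$; in the last step we have used that $-\pi$ is a $p$-th power.

The polynomial $\lambda^{-p}\bigl((1 + \lambda X)^{p} - 1\bigr) - u$ is monic with coefficients in $\cO_{L}$, and reduces to $X^{p} - X - \overline{u}$. So it defines a cyclic \'etale extension of $\cO_{L}$, in which $1 + \lambda X$ is a $p$-th root of $1 + \lambda^{p}u$. The automorphism that multiplies this root by $\zeta$ reduces to $X \mapsto X+1$. Since $g(1+y)$ is a unit, the last symbol is the class of a cyclic Azumaya algebra over $\cO_{L}$, split by this extension. Its reduction is, up to a sign that depends only on conventions,
   \[
   [\overline{g}\overline{h}, \overline{g}) = \beta(\overline{h}\,d\overline{g}) = -\beta(\overline{g}\,d\overline{h}). \qedhere
   \]
\end{proof}

The point of this section is that certain Kummer classes cannot be deformed to trivial ones along a line, if a tight set of relations has to be preserved.

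\begin{proposition}\label{prop:no-line}
Let $W \subseteq \alt\FF_{p}^{n}$ be a tight subgroup, and let $F$ be a smooth field with coordinates $y_{1}$, \dots,~$y_{d}$, where $d \geq n$. There are no rational functions $b_{1}$, \dots,~$b_{n} \in F(t)$ such that
\begin{enumeratea}
\item $b_{i}(0) = 1 + \pi y_{i}$ and $b_{i}(\infty) = 1$ for all $i$, and
\item $\sum_{i<j} c_{ij}\,(b_{i}, b_{j}) = 0$ in $\Br F(t)$ for all $\sum_{i<j} c_{ij}\,e_{i} \wedge e_{j} \in W$.
\end{enumeratea}
\end{proposition}

\begin{proof}
Suppose that there are. For $\rho > 0$ let $|\cdot|_{\rho}$ be the Gauss norm on $F(t)$ with $|t|_{\rho} = \rho$. We extend it to forms over $C$, using the basis $\dlog y_{1}$, \dots,~$\dlog y_{d}$, $\dlog t$. If $\xi \neq 0$, then $\log_{p}|\xi|_{\rho}$ is a continuous piecewise affine function of $\log_{p}\rho$, with finitely many pieces and with rational coefficients. Set
   \[
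   \xi_{i} = \pi^{-1}\dlog b_{i}, \qquad \Xi = \xi_{1} \wedge \dots \wedge \xi_{n},
   \]
and consider the closed subset
   \[
   S = \bigl\{\rho > 0 \bigm| |\Xi|_{\rho} = 1 \text{ and } |\xi_{i}|_{\rho} \leq 1 \text{ for all } i\bigr\}
   \]
of the positive real numbers.

The coefficients of $\xi_{i} - dy_{i}/(1 + \pi y_{i})$ vanish at $t = 0$; hence $S$ contains all sufficiently small $\rho$. The coefficients of $\xi_{i}$ vanish at $t = \infty$; hence $S$ is bounded above. So $S$ has a largest element $\rho_{0}$, and $\log_{p}\rho_{0}$ is rational. Choose $c \in C$ with $|c| = \rho_{0}$, and set $\tau = t/c$. With the norm $|\cdot|_{\rho_{0}}$ the field $F(t)$ is smooth, with coordinates $y_{1}$, \dots,~$y_{d}$, $\tau$, and its residue field is $K = \overline{F}(\tau)$.

By Lemma~\ref{lem:kummer} we can write $b_{i} = h_{i}^{p}(1 + \pi g_{i})$. Let $a_{i} \in K$ be the reduction of $g_{i}$. Then $\overline{\xi}_{i} = da_{i}$ and $\overline{\Xi} = \omega_{a}$. Since $|\Xi|_{\rho_{0}} = 1$ we have $\omega_{a} \neq 0$; in particular the $g_{i}$ are units. By Lemma~\ref{lem:symbol}, the relations (b) hold in the Brauer group of the valuation ring, and their reductions say that $a$ kills $W$. Hence $\omega_{a}$ is unramified.

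In particular $\omega_{a}$ is regular at all closed points of $\PP^{1}_{\overline{F}}$. So it is a global section of the sheaf
   \[
   \bigl(\Omega^{n}_{\overline{F}} \otimes \cO\bigr) \oplus \bigl(\Omega^{n-1}_{\overline{F}} \otimes \cO(-2)\bigr)
   \]
on this line, that is, a non-zero element of $\Omega^{n}_{\overline{F}}$. If $v$ is the valuation of $K$ at $\tau = \infty$, it follows that $v(\omega_{a}) = 0$. Since $W$ is tight, we conclude that $v(da_{i}) \geq 0$ for all $i$.

Now, if $\xi$ is a form with $|\xi|_{\rho_{0}} = 1$, then for $\rho$ slightly larger than $\rho_{0}$ we have
   \[
   |\xi|_{\rho} = (\rho/\rho_{0})^{-v(\overline{\xi})}.
   \]
This is clear for a polynomial, for which $-v(\overline{\xi})$ is the degree of the reduction. It follows for rational functions by taking quotients, and then for forms, because the coefficients of norm less than $1$ at $\rho_{0}$ do not contribute near $\rho_{0}$. Applying this to $\Xi$ and to the $\xi_{i}$, we see that $S$ contains numbers larger than $\rho_{0}$. This is a contradiction.
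\end{proof}

\section{The proofs of the Theorems on classifying spaces}\label{sec:proofs}

We begin with the construction of $G_{W}$, following \cite[Section~4]{erol-valloni}. The algebra
   \[
   k\langle X, D\rangle/(DX - XD - 1,\, X^{p},\, D^{p})
   \]
is a matrix algebra of degree $p$, on which $\alpha_{p}^{2}$ acts by translating $X$ and $D$. This gives a homomorphism $\alpha_{p}^{2} \to \mathrm{PGL}_{p}$. Pulling back $\mathrm{SL}_{p}$, we get a central extension $H$ of $\alpha_{p}^{2}$ by $\mu_{p}$.

The $\alpha_{p}$-torsors over a field $K$ are given by the equations $x^{p} = b$, with $b \in K$. By \cite[Theorem~4.2]{erol-valloni}, the twist of the algebra above by the $\alpha_{p}^{2}$-torsor corresponding to $(b,b')$ has Brauer class $\pm\beta(b\,db')$, for a fixed sign. (The twist has generators with $X^{p} = b$ and $D^{p} = b'$, and $x = XD$ satisfies $x^{p} - x = bb'$ and $Dx = (x+1)D$.) This class is the obstruction to lifting the torsor to $H$.

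For $w = \sum_{i<j} c_{ij}\,e_{i} \wedge e_{j} \in \alt V$, let $H_{w}$ be the Baer sum of the pullbacks of $H$ along the homomorphisms
   \[
   \alpha_{p}^{n} \longrightarrow \alpha_{p}^{2}, \qquad (x_{1}, \dots, x_{n}) \longmapsto \bigl(c_{ij}^{1/p}x_{i},\, x_{j}\bigr).
   \]
It is a central extension of $\alpha_{p}^{n}$ by $\mu_{p}$. The obstruction to lifting to $H_{w}$ the torsor corresponding to $(a_{1}, \dots, a_{n})$ is $\pm\beta_{a}(w)$. We define $G_{W}$ as the fiber product over $\alpha_{p}^{n}$ of the groups $H_{w}$, where $w$ runs through a basis of $W$ over $\FF_{p}$.

\begin{proof}[Proof of Theorem~\ref{thm:infinitesimal}]
Let $U$ be a generically free representation of $G_{W}$, and set $K = k(U)^{G_{W}}$. The spectrum of $k(U)$ is a $G_{W}$-torsor over $K$. The induced $\alpha_{p}^{n}$-torsor is the spectrum of an algebra
   \[
   K[x_{1}, \dots, x_{n}]/(x_{1}^{p} - a_{1}, \dots, x_{n}^{p} - a_{n}).
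   \]
This algebra is contained in $k(U)$, so it is a field. Hence the $a_{i}$ are $p$-independent, and the $da_{i}$ are linearly independent over $K$. Since the torsor lifts to $G_{W}$, the map $a$ kills $W$.

If $W$ is unramified, then $\omega_{a}$ is a non-zero unramified form. If $W = W_{\Gamma,q}$ and $\Gamma$ contains an odd cycle, the product of the $da_{i}$ over the vertices of the cycle is one, by Corollary~\ref{cor:cycle}. In both cases $K$ is not separably unirational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
By Proposition~\ref{prop:stable-tight} and Corollary~\ref{cor:cycle}, in all three cases we can renumber the coordinates so that $W_{P}$ contains a tight subgroup $W' \subseteq \alt\FF_{p}^{r}$, for some $r \leq n$. The fields $\CC$ and $C$ are isomorphic, so we work over $C$, with the notation of Section~\ref{sec:lifting}.

Over an extension of $C$, a torsor under $P/[P,P]$ is given by $n$ Kummer classes $b_{1}$, \dots,~$b_{n}$. Since $P$ has odd exponent $p$, the class of the central extension $P$ has no Bockstein component, and is determined by the commutator map. So the torsor lifts to $P$ if and only if
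   \begin{equation}\label{eq:lifting}
   \sum_{i<j} c_{ij}\,(b_{i}, b_{j}) = 0 \quad\text{for all}\quad \sum_{i<j} c_{ij}\,e_{i} \wedge e_{j} \in W_{P}.
   \end{equation}

Consider the smooth field $C(y_{1}, \dots, y_{n})$. By Lemma~\ref{lem:symbol} it has a finite extension $F$, which is smooth with the same coordinates, over which all the classes $(1 + \pi y_{i}, 1 + \pi y_{j})$ vanish. So there is a $P$-torsor $T$ over $F$ whose Kummer classes are the $1 + \pi y_{i}$.

Suppose that $\rB P$ is retract rational. Let $U$ be a faithful representation of $P$. Then there are a non-empty open subset $X \subseteq U/P$ over which $U \to U/P$ is a torsor, an open subset $N$ of an affine space, and morphisms $\iota\colon X \to N$ and $N \to X$ whose composite is the identity. The twist of $U$ by $T$ is a vector space over the infinite field $F$, so its rational points are dense. Hence $T$ is the fiber over some point $x \in X(F)$. Choose also a point $x' \in X(C)$, and pull back the torsor along the rational map
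   \[
   \PP^{1}_{F} \dashrightarrow N \longrightarrow X, \qquad t \longmapsto \frac{\iota(x) + t\,\iota(x')}{1+t}.
   \]
We obtain a $P$-torsor over an open subset of $\PP^{1}_{F}$ containing $0$ and $\infty$. Its fiber at $0$ is $T$, and its fiber at $\infty$ is trivial.

The Kummer classes of this torsor are represented by functions $b_{i} \in F(t)$ that are invertible at $0$ and $\infty$, and satisfy \eqref{eq:lifting}. After multiplying them by $p$-th powers, we may assume that $b_{i}(0) = 1 + \pi y_{i}$ and $b_{i}(\infty) = 1$. The functions $b_{1}$, \dots,~$b_{r}$ contradict Proposition~\ref{prop:no-line}, applied to $W'$.
\end{proof}

\section{On the remaining cases}\label{sec:final}

The bound $q \geq n+2$ in Theorem~\ref{thm:stable} is close to optimal. Let $\Gamma$ consist of $r$ triangles with one common vertex, so that $n = 2r+1$. Consider weights as in Theorem~\ref{thm:graph}. In each triangle the two edges through the common vertex must have the same weight $t_{l}$, and the third edge must have weight $1 - t_{l}$. We need $t_{l} > 1/q$ and $\sum_{l} 2t_{l} = 1$. Hence, for $q \geq 5$, the group $W_{\Gamma,q}$ is unramified exactly when $q \geq n$. Stability depends only on the $k$-span of $W$, so $W_{\Gamma,q}$ is stable for all $q$. Thus for $5 \leq q < n$ it is stable without being unramified.

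When $W$ is not unramified we do not know, in general, whether $\rB G_{W}$ is retract rational. For bipartite graphs the forms $\omega_{a}$ give no information; the first case that we cannot decide is the cycle of length $4$. We also have no exact criterion for graphs when $q \leq 4$. Finally, the argument of Section~\ref{sec:lifting} uses the inequality $|p| < |\pi|$, which fails for $p = 2$; so we have not lifted Theorem~\ref{thm:two} to characteristic~$0$.

\end{document}
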